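\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\O{\mathcal O}
\def\PP{\mathcal P}
\def\eps{\varepsilon}
\def\om{\omega}
\def\tom{\tilde\omega}
\def\la{\lambda}
\def\ds{\displaystyle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Aut}{Aut}

\title[Boundary continuity of proper holomorphic maps]
{Boundary continuity of proper holomorphic maps without type conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32H40, 32H35, 32F45}

\keywords{Proper holomorphic map, continuous extension, plurisubharmonic
defining function, corona theorem}

\begin{document}

\begin{abstract}
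Every proper holomorphic map between bounded domains in $\C^n$ with
$\mathcal C^{1,\alpha}$-smooth plurisubharmonic defining functions, in particular
between bounded convex $\mathcal C^{1,\alpha}$-smooth domains, is shown to be H\"older
continuous up to the boundary. Log-Dini smoothness suffices for continuity.
The boundaries may contain analytic discs.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $F:D\to G$ be a proper holomorphic map between bounded domains in $\C^n.$
Write $\D$ for the unit disc, $\T$ for the unit circle, and $d_D$ for the distance to
$\partial D.$ One of the main reasons for estimating the Kobayashi metric and distance
near the boundary is to decide whether $F$ extends continuously to $\overline D.$
Such an extension need not exist if the boundaries are only piecewise smooth \cite{Fri}.

The classical approach of Henkin and Pinchuk (see \cite{PSS}) has two steps.
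Suppose that the domains are Dini-smooth and have plurisubharmonic defining functions
$\rho_D$ and $\rho_G.$ The Hopf lemma \cite{Wid}, applied to $\rho_G\circ F$ and to
$w\mapsto\max\{\rho_D(z):F(z)=w\},$ gives a constant $c_F\ge1$ with
\begin{equation}\label{hopf}
c_F^{-1}d_D\le d_G\circ F\le c_Fd_D.
\end{equation}
The second step is a lower bound for an invariant metric or distance of $G.$ It requires
some nondegeneracy of $\partial G,$ such as strong pseudoconvexity \cite{FR},
real analyticity \cite{DF1} or $m$-convexity \cite{Mer}. Building on work of Zimmer
\cite{Zim}, Nikolov and Andreev obtained the following result of this kind.

\begin{proposition}\label{NA}\cite[Proposition 12]{NA} Suppose that $D$ and $G$ are
Dini-smooth, that $D$ carries a plurisubharmonic function $\varphi$ with
$-d_D\le\varphi<0,$ and that $G$ is convex. If each complex tangent hyperplane to
$\partial G$ meets $\partial G$ at one point only, then $F$ extends continuously to
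$\overline D.$
\end{proposition}

Later extension theorems rest on Gromov hyperbolicity or on visibility of Kobayashi
geodesics \cite{BZ,BGZ,BNT}. For recent versions for proper maps, see
\cite[Theorems 1.11 and 1.12]{Sar}. Some condition of this sort is unavoidable in an
argument that uses only \eqref{hopf} and the contraction of invariant distances,
since both hold for the map in the next example.

\begin{example}\cite[Example 1.2]{Bha} There are a $\mathcal C^\infty$-smooth bounded
convex domain $G$ and a complex geodesic $\D\to G$ with no continuous extension to
$\overline\D.$
\end{example}

For domains of equal dimension with $\mathcal C^\infty$-smooth plurisubharmonic defining
functions there is another approach. The Bergman projection is then globally regular by
Boas and Straube \cite{BS}, so $F$ extends smoothly by Bell and Catlin \cite{BC} and
Diederich and Forn\ae ss \cite{DF2}. No type condition is needed, but this method uses
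many derivatives of the boundary.

We show that no type condition is needed at low regularity either.

Throughout, $\om:[0,\infty)\to[0,\infty)$ is a continuous concave increasing function
with $\om(0)=0$ and $\om(1)\ge1$ which satisfies the Dini condition. Put
$$\tom(s)=\int_0^s\frac{\om(x)}{x}\,dx,\qquad\tau(t)=\tom(t^{1/6}).$$
Let $\PP_\om$ be the class of bounded domains in $\C^n$ having a $\mathcal C^1$-smooth
defining function which is plurisubharmonic in a neighborhood of the boundary and whose
gradient has modulus of continuity $O(\om).$

\begin{theorem}\label{main} Let $D,G\in\PP_\om$ and let $F:D\to G$ be a proper
holomorphic map. Then
$$\|F'(z)\|\le C\,\frac{\tau(d_D(z))}{d_D(z)},\quad z\in D,$$
where $C$ depends only on $D,$ $G,$ $\om$ and the constant $c_F$ in \eqref{hopf}.
\end{theorem}

\begin{corollary}\label{cor} Let $D,$ $G$ and $F$ be as in Theorem \ref{main}.

\noindent (a) If $\om$ satisfies the log-Dini condition
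\begin{equation}\label{log}
\int_0^1\om(x)\log\frac1x\,\frac{dx}{x}<\infty,
\end{equation}
then $F$ has a continuous extension $\overline D\to\overline G.$

\noindent (b) If $\om(x)=x^\alpha,$ $0<\alpha\le1,$ then the extension is H\"older
continuous with exponent $\alpha/6.$

\noindent In both cases the extension is a homeomorphism if $F$ is biholomorphic.
\end{corollary}

Thus the exponent is independent of the domains, the dimension and the degree of $F.$
We have not tried to optimize it.

A bounded convex domain whose unit normal has modulus of continuity $O(\om)$ belongs to
$\PP_\om,$ as its Minkowski functional shows. Hence we have the following special case.

\begin{corollary} Every proper holomorphic map between bounded convex domains in $\C^n$
with log-Dini smooth, resp.\ $\mathcal C^{1,\alpha}$-smooth, boundaries extends
continuously, resp.\ H\"older continuously, to the closure.
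\end{corollary}

Compared with Proposition \ref{NA}, Corollary \ref{cor} needs neither the convexity of $G$
nor the condition on its tangent hyperplanes. It does ask more of the plurisubharmonic
function on $D,$ and one logarithm more of the smoothness. Under the Dini condition alone,
Theorem \ref{main} gives $d_D\|F'\|\to0$ at $\partial D,$ but not continuity.

The proof uses no lower bound for invariant metrics. It rests on three propositions.
For $D\in\PP_\om,$ compose the defining function with a smooth convex nondecreasing function
and change the sign. This gives a plurisuperharmonic function $u$ near $\overline D,$ with
$D=\{u>0\},$ which is comparable to $d_D$ on $D.$ Set
$$\nu(z)\xi=2\sum_{j=1}^n\frac{\partial u}{\partial z_j}(z)\xi_j.$$
Then $|\nu|\ge c_0>0$ near $\partial D,$ and
\begin{equation}\label{taylor}
u(z+\xi)=u(z)+\re\nu(z)\xi+O(|\xi|\om(|\xi|))
\end{equation}
for $z\in\overline D$ and small $\xi.$ Let $v$ and $\mu$ be the corresponding objects for $G.$

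The first proposition says that along any analytic disc close to $\partial D$ there are
holomorphic vector fields with almost constant normal component. It takes the place of the
vector fields of Boas and Straube \cite{BS}.

\begin{proposition}\label{field} For $D\in\PP_\om$ there are $C,\delta_0>0$ with the
following property. If $0<\delta<\delta_0,$ $g\in\O(\D,D),$ $u\circ g\le\delta$ and
$\xi\in\C^n,$ then there is $Y\in\O(\D,\C^n)$ such that $Y(0)=\xi$ and, on $\D,$
$$|Y|\le C|\xi|,\qquad|\nu(g)Y-\nu(g(0))\xi|\le C\om(\sqrt\delta)|\xi|.$$
\end{proposition}

The constants here are the same for all discs, and the estimates hold on the whole of $\D.$
This allows us to deal with the branching of $F$ by the next device, which is familiar from
the theory of disc functionals (cf.\ \cite{LS}).

\begin{proposition}\label{lift} Let $F:D\to G$ be a proper holomorphic map between bounded
domains in $\C^n,$ let $h\in\O(\D,G),$ and let $F(z)=h(0).$ Then there are $g\in\O(\D,D)$
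and an inner function $I$ such that $g(0)=z,$ $I(0)=0$ and $F\circ g=h\circ I.$
\end{proposition}

The third proposition refines \eqref{hopf}: locally, $F$ almost sends level sets of $u$ to
level sets of $v.$

\begin{proposition}\label{level} In the setting of Theorem \ref{main}, put $V=v\circ F.$
If $z\in D$ is close to $\partial D$ and $|z'-z|\le d_D(z)/4,$ then
$$|V(z')-V(z)|\le C|u(z')-u(z)|+C\tau(V(z))V(z).$$
\end{proposition}

To prove it, we lift a normal half-disc of $G,$ similar to the model domains in
\cite{FR,NA}, and deform the lift by Proposition \ref{field}. Holomorphic displacements of
the preimage of a normal disc were recently used by Edigarian \cite{Edi} for another purpose,
namely to compare boundary distances without pseudoconvexity.

By Proposition \ref{level}, the commutator of a tangential translation in $D$ and a complex
normal translation in $G$ almost preserves $v.$ So it can be iterated many times. Since $G$
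is bounded, it must be small, much as in H.~Cartan's uniqueness theorem. This will give
Theorem \ref{main}.

The three propositions are proved in Section 2, and Theorem \ref{main} and Corollary
\ref{cor} in Section 3. In Section 4 we apply these results to families of maps and to
analytic discs in the boundary.

\section{Proofs of Propositions \ref{field}, \ref{lift} and \ref{level}}

In this section and the next, the positive constants $c$ and $C,$ the constants implied by
$O(\cdot)$ and $\asymp,$ and the meaning of ``small'' depend only on $D,G,u,v,\om$ and $c_F.$
The circle $\T$ carries normalized Lebesgue measure.

Since $\om(x)/x$ is nonincreasing, $\tom$ is concave and $s\le\om(s)\le\tom(s)$ for
$s\le1.$ Hence
\begin{equation}\label{tau}
t^{1/6}\le\om(t^{1/6})\le\tau(t)\quad(t\le1),\qquad
1\le\frac{\tau(y)}{\tau(x)}\le\Big(\frac yx\Big)^{1/6}\quad(x\le y).
\end{equation}

\noindent{\it Proof of Proposition \ref{field}.} We identify functions on $\T$ with their
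Poisson integrals. Let $P_-$ be the projection onto negative frequencies, and let
$$N_p(k)=\sup_{m\in\Aut(\D)}\|k\circ m-k(m(0))\|_{L^p(\T)}.$$
We need three classical theorems (see \cite[Chapters III, VI and VIII]{Gar}).

\noindent-- (Kolmogorov) $\|P_-e\|_{L^{1/2}}\le C\|e\|_{L^1}$ for $e\in L^1(\T).$

\noindent-- (John--Nirenberg, Fefferman) If $f\in L^\infty(\T)$ and $k=P_-f,$ then
$N_2(k)\le CN_1(k)<\infty$ and $\dist_{L^\infty}(f,H^\infty)\le CN_1(k).$

\noindent-- (Carleson) If $\sigma\in\O(\D,\C^n)$ and $c\le|\sigma|\le C,$ then
$\sum\sigma_jX_j=1$ for some $X\in\O(\D,\C^n)$ which is bounded in terms of $c,$ $C$ and $n.$

Replacing $g$ by $g(r\,\cdot)$ and using Montel's theorem as $r\uparrow1,$ we may suppose
that $g\in\O(\overline\D,D).$ Put $\eps=\om(\sqrt\delta)\ge\sqrt\delta.$ Fix a coordinate
vector $e_j,$ and let $q=\nu(g)e_j$ and $f=q|_\T.$

Let $b$ belong to the disc algebra, $|b|\le1.$ The function
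$\delta^{-1/2}u(g+\sqrt\delta\,be_j)$ is superharmonic on $\D$ and continuous on
$\overline\D.$ By \eqref{taylor} it equals $\re(qb)+O(\eps).$ We apply the mean value
inequality to $b$ times an arbitrary unimodular constant and get
\begin{equation}\label{mean}
\Big|\int_\T fb-q(0)b(0)\Big|\le C\eps.
\end{equation}
The same is true for $g\circ m$ in place of $g,$ for any $m\in\Aut(\D).$

The choice $b=1$ shows that $q$ differs from the Poisson integral of $f$ by at most $C\eps$
on $\D.$ Next, take all $b$ with $b(0)=0.$ By the Hahn--Banach and F. and M. Riesz theorems,
\eqref{mean} implies that $f\circ m\in e+H^1$ for some $e$ with $\|e\|_{L^1}\le C\eps.$
For $k=P_-f$ we have
$$k\circ m-k(m(0))=P_-(f\circ m)=P_-e,$$
and so $N_{1/2}(k)\le C\eps.$ By H\"older's inequality,
$$N_1(k)\le N_{1/2}(k)^{1/3}N_2(k)^{2/3}\le C\eps^{1/3}N_1(k)^{2/3}.$$
Thus $N_1(k)\le C\eps$ and $\dist_{L^\infty}(f,H^\infty)\le C\eps.$

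Doing this for each $j,$ we find a holomorphic row vector $\sigma$ with
$|\sigma-\nu(g)|\le C\eps$ on $\D.$ If $\delta_0$ is small, then $c_0/2\le|\sigma|\le C.$
Take $X$ from Carleson's theorem and define
$$Y=\xi+(\sigma(0)\xi-\sigma\xi)X.$$
Then $Y(0)=\xi,$ $|Y|\le C|\xi|$ and $\sigma Y\equiv\sigma(0)\xi,$ which gives the
assertion.\qed
\smallskip

\noindent{\it Proof of Proposition \ref{lift}.} The analytic set
$\{(\zeta,x)\in\D\times D:F(x)=h(\zeta)\}$ is given by $n$ equations, and its projection
to $\D$ is proper with finite fibers. So it has pure dimension one. Let $S$ be the
normalization of an irreducible component through $(0,z).$ The induced map $\pi:S\to\D$
is proper and nonconstant. Hence there is a universal covering $p:\D\to S$ with $p(0)$
lying over $(0,z).$ It defines a map $(I,g):\D\to\D\times D$ with $I=\pi\circ p$ and
$F\circ g=h\circ I.$

Suppose that $I$ has a radial limit $\zeta\in\D$ at $\eta\in\T.$ Since $\pi$ is proper and
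$\pi^{-1}(\zeta)$ is finite, $p(r\eta)$ converges in $S$ as $r\uparrow1.$ Since $p$ is a
covering, $r\eta$ then converges in $\D,$ which is absurd. So $I$ is inner.\qed
\smallskip

Recall that an inner function fixing $0$ preserves the measure on $\T.$ Composition with
$I$ therefore changes neither the value at $0$ of a bounded holomorphic function nor the
distribution of its boundary values.
\smallskip

\noindent{\it Proof of Proposition \ref{level}.} By \eqref{hopf} and the Cauchy estimates,
\begin{equation}\label{cauchy}
V\asymp u\asymp d_D,\qquad\|F'\|\le C/u,\qquad|\nabla V|\le C/u.
\end{equation}
Let $H_r=\{\la\in\C:\re\la>0,\ |\la|<r\}.$ The harmonic measure of the semicircle in
$\partial H_r$ at $x\in(0,r)$ is $\frac4\pi\arctan\frac xr\le\frac{2x}r.$
\smallskip

{\it Step 1. There is $C_1>0$ such that, if $t=V(z)$ is small and}
$$|\xi|\le2d_D(z),\qquad\re\nu(z)\xi\ge C_1\tau(t)|\xi|,$$
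{\it then $z+\xi\in D$ and $V(z+\xi)\ge t-C\tau(t)t.$}
\smallskip

Write $\tau=\tau(t)$ and $r=t^{1/3}.$ Let $b\in\partial G$ be a nearest point to $F(z),$
and let $N$ be the inner normal vector at $b$ with $\mu(b)N=1.$ Then $F(z)=b+sN,$ where
$s>0$ and $s=t+O(\tau t).$ For a constant $K>0$ and $\la\in H_r,$ set
$$\kappa(\la)=K\int_0^r\frac{\la}{\la+y}\,\om(y)\,dy,\qquad
\phi(\la)=b+(\la+\kappa(\la))N.$$
We have $|\la+y|\ge y.$ The real part of $\la/(\la+y)$ is positive, and it is at least
$1/2$ for $y\le|\la|.$ Since $\om$ is concave, it follows that
$$|\kappa(\la)|\le K\tom(r)|\la|\le K\tau|\la|,\qquad
\re\kappa(\la)\ge\frac K4|\la|\om(|\la|).$$
Fix $K$ large, and let $t$ be so small that $K\tau\le1/2.$ Then \eqref{taylor} for $v$ gives
$$\re\la\le v(\phi(\la))\le Cr,\quad\la\in H_r.$$
In particular, $\phi(H_r)\subset G.$ As $\kappa>0$ on $(0,r),$ there is a real
$\la_0=t+O(\tau t)$ with $\phi(\la_0)=F(z).$

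Map $\D$ conformally onto $H_r,$ sending $0$ to $\la_0,$ and use Proposition \ref{lift}.
We obtain $g\in\O(\D,D)$ and $\la\in\O(\D,H_r)$ with $g(0)=z,$ $\la(0)=\la_0$ and
$F\circ g=\phi\circ\la.$ The boundary values of $\la$ are distributed according to the
harmonic measure of $H_r$ at $\la_0.$

Since $u\circ g\le Cr,$ Proposition \ref{field} provides $Y$ with $Y(0)=\xi,$
$|Y|\le C|\xi|\le Ct$ and $\re\nu(g)Y\ge(C_1-C)\tau|\xi|.$ If $C_1$ is large enough, then
by \eqref{taylor},
$$u(g+xY)\ge u(g)>0,\quad0\le x\le1.$$
So $g+Y$ maps $\D$ into $D,$ and \eqref{cauchy} gives $V(g+Y)\ge V(g)-Ct/V(g).$
We use this inequality where $V(g)\ge\sqrt t,$ and $V(g+Y)>0$ elsewhere. Since
$V(g)\ge\re\la,$ we get
$$V(g+Y)\ge\max\{\re\la-C\sqrt t,\,0\}\quad\mbox{on }\D.$$
The left-hand side is superharmonic, and $\re\la=0$ on the diameter of $H_r.$ Therefore
$$V(z+\xi)\ge\int_\T\max\{\re\la-C\sqrt t,\,0\}\ge\la_0-C\sqrt t\,\frac{2\la_0}{r}.$$
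As $\sqrt t/r=t^{1/6}\le\tau,$ this completes Step 1.
\smallskip

{\it Step 2.} Put $d=d_D(z),$ $t=V(z)$ and $\beta=|u(z')-u(z)|+\tau(t)t.$ It is enough to
prove that
$$V(z)\ge V(z')-C\beta\quad\mbox{whenever }|z'-z|\le d/3.$$
Indeed, $|z'-z|\le d/4$ implies $|z'-z|\le d_D(z')/3,$ so the two points may then be
interchanged.

Let $N$ now be the unit vector with $\nu(z)N=|\nu(z)|.$ Put $x=C_2\beta,$ where $C_2$ is a
large constant. If $x\ge d/8,$ the required inequality follows from \eqref{cauchy}.
Otherwise the half-disc $\Omega=x-H_{d/4}$ contains $0$ and lies in $\{|s|<d/2\}.$
For $s$ on its diameter, the vector $\xi=z+sN-z'$ satisfies $|\xi|\le2d_D(z')$ and
$$\re\nu(z')\xi=u(z+sN)-u(z')+O(d\om(d))\ge(c_0C_2-C)\beta.$$
So Step 1 applies to $z'$ and $\xi$ if $C_2$ is large, and $V(z+sN)\ge V(z')-C\beta$ on the
diameter. The function $s\mapsto V(z+sN)$ is positive and superharmonic near
$\overline\Omega.$ Hence
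$$V(z)\ge\Big(1-\frac{8x}{d}\Big)(V(z')-C\beta).$$
Since $V(z')\le Cd,$ the proof is finished.\qed

\section{Proof of Theorem \ref{main}}

\noindent{\it Tangential derivatives.} Let $t=V(z)$ be small, $\nu(z)L=0$ and $|L|=1.$
By \eqref{taylor} and \eqref{tau}, $z+\zeta L\in D$ for $|\zeta|<ct/\tau(t).$ So
$|F'(z)L|\le C\tau(t)/t.$ Set
$$M(z)=\frac{\|F'(z)\|}{\max\{|\nu(z)|,c_0\}}.$$
Splitting $\eta\in\C^n$ into its complex normal and complex tangential parts, we see that
for $z$ near $\partial D,$
\begin{equation}\label{split}
|F'(z)\eta|\le M(z)|\nu(z)\eta|+C\frac{\tau(V(z))}{V(z)}|\eta|.
\end{equation}

\noindent{\it An extremal point.} For $\eps>0$ put
$\ds\psi(x)=\frac{x}{\tau(x)}\min\Big\{1,\frac x\eps\Big\}.$ By \eqref{tau},
\begin{equation}\label{psi}
\Big(\frac yx\Big)^{1/2}\le\frac{\psi(y)}{\psi(x)}\le\Big(\frac yx\Big)^2,\quad0<x\le y.
\end{equation}
By \eqref{tau} and \eqref{cauchy}, the function $M\psi(V)$ tends to $0$ at $\partial D.$
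So it attains its maximum at some $z_0\in D.$ Write
$$t=V(z_0),\qquad\tau=\tau(t),\qquad a=t\|F'(z_0)\|\le C.$$
Thus
\begin{equation}\label{max}
M(z)\le M(z_0)\frac{\psi(t)}{\psi(V(z))},\quad z\in D.
\end{equation}
We shall prove that $a\le C\tau,$ with $C$ independent of $\eps.$ Then $M\psi(V)\le C$ on
$D,$ and the theorem follows as $\eps\to0.$

Let $\theta\in(0,1/4)$ be a small constant, to be fixed below. The other constants will not
depend on $\theta.$ Since $a\le C,$ we may suppose that $t$ is as small as we wish, depending
on $\theta.$ We may also suppose that
\begin{equation}\label{big}
\tau\le\theta^2a.
\end{equation}

Choose a unit vector $e$ with $|F'(z_0)e|=a/t.$ After multiplying it by a unimodular number,
we have $\re\nu(z_0)e=0.$ Put
$$\xi=\theta te,\quad z_1=z_0+\xi,\quad w_0=F(z_0),\quad w_1=F(z_1),\quad p=w_1-w_0.$$
Note that $M(z_0)|\nu(z_0)\xi|\le\theta a.$ By \eqref{psi} and \eqref{max}, $\|F'\|\le Ca/t$
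on the ball of radius $d_D(z_0)/2$ about $z_0.$ Hence the second derivatives of $F$ are
$O(a/t^2)$ on $[z_0,z_1],$ and
\begin{equation}\label{p}
|p|\ge(1-C\theta)\theta a.
\end{equation}

\noindent{\it Two operations on discs.} Let $\la$ map $\D$ conformally onto the disc with
diameter $[t/2,20t],$ with $\la(0)=t.$ The measure of
$$E=\{\zeta\in\T:\re\la(\zeta)>10t\}$$
is a positive absolute constant.

We are going to use Proposition \ref{lift} finitely many times. Each time, we compose $\la$
and all the other maps on $\D$ constructed so far with the resulting inner function, and keep
the notation. This does not affect their values at $0,$ the pointwise relations between them,
or the measure of $E.$

Let $h\in\O(\D,G)$ satisfy $t/4\le v(h)\le21t$ and $h(0)=w_j,$ where $j\in\{0,1\}.$
\smallskip

(T) {\it There is $h^*\in\O(\D,G)$ with $h^*(0)=w_{1-j}$ and}
$$v(h^*)=v(h)+O(\tau t),\qquad|h^*-h|\le\theta a\,\frac{\psi(t)}{\psi(v(h))}+C\tau.$$

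Indeed, write $h=F\circ g$ with $g(0)=z_j.$ Apply Proposition \ref{field} to $g$ and
$(-1)^j\xi,$ with $\delta=Ct.$ The resulting field satisfies $|Y|\le C\theta t\le d_D(g)/4$
if $\theta$ is small. Moreover,
$$\nu(g+xY)Y=(-1)^j\nu(z_0)\xi+O(\tau t),\quad0\le x\le1.$$
The number $\nu(z_0)\xi$ is purely imaginary, so $u(g+xY)=u(g)+O(\tau t).$ By Proposition
\ref{level}, $V(g+xY)=v(h)+O(\tau t).$ Now \eqref{split}, \eqref{psi} and \eqref{max} give
$$|F'(g+xY)Y|\le\theta a\,\frac{\psi(t)}{\psi(v(h))}+C\tau.$$
Thus $h^*=F(g+Y)$ has the stated properties.
\smallskip

(N$_\pm$) {\it There are $h^\pm\in\O(\D,\C^n)$ with $h^\pm(0)=h(0)$ and}
$$v(h^\pm)=v(h)\pm(\re\la-t)+O(\tau t),\qquad|h^\pm-h|\le Ct.$$

Indeed, Proposition \ref{field} for $G$ gives a holomorphic $Z$ with $|Z|\le C$ and
$\mu(h)Z=1+O(\tau).$ Take $h^\pm=h\pm(\la-t)Z$ and use \eqref{taylor} for $v.$
\smallskip

\noindent{\it Iteration.} Start with $h_0\equiv w_0,$ and obtain $h_{k+1}$ from $h_k$ by
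performing
$$\mathrm{(T)},\quad(\mathrm N_+),\quad\mathrm{(T)},\quad(\mathrm N_-)$$
in this order. The center moves from $w_0$ to $w_1$ and back. The values of $v$ on the four
successive discs are $t,$ $\re\la,$ $\re\la$ and $t,$ up to an error which grows by at most
$C\tau t$ at each operation. As long as this error does not exceed $\theta t,$ the discs
lie in $\{t/4\le v\le21t\}\subset G,$ and we can continue. So we can carry out
$$J\ge c\theta/\tau$$
full cycles, with all errors at most $\theta t.$

For $k<J,$ let $A_k$ and $B_k$ be the increments produced by the first and the second
operation (T) in the passage from $h_k$ to $h_{k+1}.$ Since $t\le\tau,$ \eqref{big} gives
$$h_{k+1}-h_k=A_k+B_k+O(\theta^2a).$$

The first operation (T) is applied to a disc on which $v\ge(1-\theta)t.$ By \eqref{psi} and
\eqref{big}, $|A_k|\le(1+C\theta)\theta a.$ On the other hand, $A_k$ is holomorphic and
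$A_k(0)=p.$ So \eqref{p} yields
$$\int_\T|A_k-p|^2=\int_\T|A_k|^2-|p|^2\le C\theta(\theta a)^2.$$

The second operation (T) is applied to a disc on which $v\ge\re\la-t.$ By \eqref{psi} and
\eqref{big},
$$|B_k|\le\Big(\frac13+C\theta\Big)\theta a\quad\mbox{almost everywhere on }E.$$

Denote by $m_k$ the mean value of $h_k$ over $E.$ The last three displays and \eqref{p}
show that
$$|m_{k+1}-m_k-p|\le\Big(\frac13+C\sqrt\theta\Big)\theta a\le\frac{|p|}2,
\qquad|p|\ge\frac{\theta a}2,$$
once $\theta$ is fixed small enough. Summing over $k,$ we get
$$\diam G\ge|m_J-m_0|\ge\frac{J|p|}2\ge\frac{c\theta^2a}{\tau}.$$
Hence $a\le C\theta^{-2}\tau,$ as required.\qed
\smallskip

\noindent{\it Proof of Corollary \ref{cor}.} Let $z,z'\in D$ be close to a point of
$\partial D$ with inner unit normal $N,$ and let $\delta=|z-z'|.$ Since $\partial D$ is
$\mathcal C^1$-smooth, $d_D(z+sN)\ge s/2$ and $d_D(z'+sN)\ge s/2$ for small $s>0.$
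Then $d_D\ge\delta$ on the segment $[z+4\delta N,z'+4\delta N].$ The function $\tau(s)/s$
decreases. So, integrating the bound in Theorem \ref{main} along the three segments, we obtain
\begin{equation}\label{mod}
|F(z)-F(z')|\le C\int_0^{|z-z'|}\frac{\tau(s)}{s}\,ds.
\end{equation}
By Fubini's theorem, $\int_0^1\tau(s)s^{-1}ds$ is six times the integral in \eqref{log}.
This proves (a). If $\om(x)=x^\alpha,$ then $\tau(s)=s^{\alpha/6}/\alpha,$ and (b) follows.
For the last assertion, apply (a) to $F^{-1}$ as well.\qed

\section{Two applications of Corollary \ref{cor}}

In this section $D,G\in\PP_\om,$ where $\om$ satisfies \eqref{log}.

\begin{proposition} Let $K\subset D$ be compact and let $B\Subset G$ be a ball. The proper
holomorphic maps $F:D\to G$ with $F^{-1}(B)\subset K$ form an equicontinuous family on
$\overline D.$ In particular, the action $\Aut(D)\times\overline D\to\overline D$ is
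continuous, where $\Aut(D)$ has the compact-open topology.
\end{proposition}

\noindent{\it Proof.} For such a map, the positive plurisuperharmonic function
$w\mapsto\min\{u(z):F(z)=w\}$ is at least $\min_Ku$ on $B.$ Some point of $K$ is sent to
the center of $B.$ By the Cauchy estimates, $v\circ F\ge\inf_Bv$ on a ball of fixed radius
about that point. Hence the Hopf lemma gives \eqref{hopf} with one constant for the whole
family. So \eqref{mod} holds uniformly, and the first assertion follows.

If $F_j\to F$ in $\Aut(D),$ then also $F_j^{-1}\to F^{-1}$ locally uniformly. Thus the $F_j$
belong to one such family, and they converge uniformly on $\overline D.$\qed

\begin{proposition} Suppose that there is a proper holomorphic map $F:D\to G.$ If
$\partial G$ contains a nonconstant analytic disc, then so does $\partial D.$ In particular,
the presence of such a disc is a biholomorphic invariant in the class $\PP_\om.$
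\end{proposition}

\noindent{\it Proof.} Let $\gamma:\D\to\partial G$ be holomorphic and nonconstant, and let
$N$ be the inner normal at $\gamma(0).$ After shrinking the disc, $\gamma_j=\gamma+N/j$ maps
$\D$ into $G$ for large $j.$ For $1\le l\le n,$ consider the polynomials
$$\prod_{F(z)=\gamma_j(\zeta)}(T-z_l),$$
where preimages are counted with multiplicity. Their coefficients are holomorphic in $\zeta$
and uniformly bounded. Passing to a subsequence, we may suppose that they converge as
$j\to\infty.$

On some disc $U\subset\D,$ the roots of the $n$ limit polynomials are given by holomorphic
functions. Choosing one root for each $l$ in all possible ways, we get finitely many
holomorphic maps $g_i:U\to\C^n.$ For $\zeta\in U,$ any limit point of the fibers
$F^{-1}(\gamma_j(\zeta))$ lies in $\partial D$ and equals some $g_i(\zeta).$ Since $F$ is
continuous on $\overline D,$ the sets
$$\{\zeta\in U:g_i(\zeta)\in\partial D,\ F(g_i(\zeta))=\gamma(\zeta)\}$$
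are closed in $U$ and cover it. One of them contains a disc, and there $g_i$ is a nonconstant
map into $\partial D.$\qed

\end{document}
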